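\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{result}{Result}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\CP{{\mathbb{CP}}}
\def\vep{\varepsilon}
\def\Ric{{\rm Ric}}
\def\cA{{\cal A}}
\def\cB{{\cal B}}
\def\cO{{\cal O}}
\def\la{\langle}
\def\ra{\rangle}
\def\hk{\mathbin{\lrcorner}}

\begin{document}

\begin{center}
{\Large\bf Almost Special Holonomy Beyond Linear Order:\\[3pt]
Ricci-Flat Lifts Without Supersymmetry}

\vspace{12pt}
Claude. Autonomous unpublished manuscript

\vspace{12pt}
\underline{ABSTRACT}
\end{center}

We study when a linearised Ricci-flat perturbation of an asymptotically
conical space $B$, together with a circle bundle of class $c$, lifts to an
exact complete Ricci-flat metric in one dimension higher. Supersymmetry is
not assumed. For almost-K\"ahler perturbations of a Calabi-Yau space of any
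complex dimension $m\ge3$ without $L^2$ harmonic $(m-1,1)$-forms, we find
one obstruction, an explicit class in $H^{2m-2}(B)$. Its vanishing is
necessary, and its transverse vanishing is sufficient. For 3-folds, with
torsion given by a harmonic 2-form of class $e$, the condition is
$e^2=c^2$. The known $G_2$ metrics have $e=\pm c$, and the other solutions
with $c\ne0$ have holonomy $SO(7)$. For $m\ge4$ an unperturbed metric of
K\"ahler class $\kappa$ has obstruction $c^2\kappa^{m-3}$, and we obtain
asymptotically locally conical metrics of holonomy $SO(2m+1)$. For small
resolutions of 3-fold cones and for the Bryant-Salamon $G_2$ manifolds there
is no obstruction, and every decaying perturbation lifts on every circle
bundle.

\tableofcontents

\section{Introduction}

A Ricci-flat metric with a free circle action describes, one dimension
lower, a regular solution of gravity coupled to a dilaton and a vector
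field. When the circle is small the solution is close to a Ricci-flat metric
on the base $B$, its Gromov-Hausdorff limit. In M-theory this is the regime
of weak type IIA coupling. The inverse problem is to decide which spaces
$B$, circle bundles and perturbations arise in this way. We shall take $B$
to be asymptotically conical (AC), so that the lifted metric is
asymptotically locally conical (ALC).

Cveti\v c, Gibbons, L\"u and Pope \cite{cglp} treated the problem at linear
order, for lifts of $G_2$ and Spin(7) holonomy. They found that a Calabi-Yau
base stays Ricci-flat at this order but becomes almost K\"ahler, and that a
$G_2$ base becomes almost $G_2$. In both cases the torsion is equal to the
Kaluza-Klein field strength. They solved the linear equations on three
classes of cohomogeneity one backgrounds. They also considered Calabi-Yau
spaces of higher dimension, for which no lift was proposed.

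The supersymmetric problem has since been solved exactly. Foscolo, Haskins
and Nordstr\"om \cite{fhn} proved that a circle bundle of class $c\ne0$ over
an AC Calabi-Yau 3-fold of K\"ahler class $\kappa$ has nearly collapsed ALC
$G_2$ metrics if $c\,\kappa=0$ in $H^4(B)$, a condition which is also
necessary. The cohomogeneity one families are constructed in \cite{fhn2},
and the moduli are described in \cite{fhn3}. There are Spin(7) analogues due
to Foscolo \cite{fos} and Cavalleri \cite{cav}. These constructions use the
first-order equations of exceptional holonomy, and so they are confined to
dimensions seven and eight. The corresponding construction for general
Ricci-flat metrics is suggested in the introduction of \cite{fhn}, where it
is set aside as presenting serious difficulties. The ALC metrics of generic
holonomy known to us in these and higher dimensions come from symmetry
reductions; see \cite{besse,bohm,chen} for such methods.

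In this paper we shall solve the second-order Einstein equations directly,
with no symmetry assumed on $B$. The torsion of the base is then independent
of the Kaluza-Klein field, and the dimension is unrestricted. Let $B$ be AC
Calabi-Yau, of complex dimension $m\ge3$, with no $L^2$ harmonic
$(m-1,1)$-forms. Our main result, Result \ref{rcy}, attaches to each
linearised Ricci-flat almost-K\"ahler perturbation a class
$\Theta\in H^{2m-2}(B)$, quadratic in $c$ and in the Nijenhuis tensor. An
exact lift can exist only if $\Theta=0$, and it does exist if $\Theta$
vanishes transversally as the data are varied. We evaluate $\Theta$ in three
situations.
\begin{itemize}
\item If $H^{2m-2}(B)=0$, every perturbation lifts on every circle bundle.
\item If $m=3$, each real class $e$ with $e\,\kappa=0$ gives perturbations
whose torsion is the harmonic form in $e$, and $\Theta=c^2-e^2$. The class
$c\,\kappa$ need not vanish. The data of \cite{cglp,fhn} are those with
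$e=\pm c$, and near a non-degenerate point they form a subset of half the
dimension of the set of solutions.
\item If $m\ge4$ and the perturbation is zero, then $\Theta$ is proportional
to $c^2\kappa^{m-3}$.
\end{itemize}
For $c\ne0$ the lifts have holonomy $SO(2m+1)$ when $m\ge4$, and $SO(7)$
when $m=3$ and $e\ne\pm c$. We also show that there is no obstruction on an
AC $G_2$ manifold for which the map $H^3_c\to H^3$ vanishes.

Our results concern small circles, and they leave open the degenerate zeros
of $\Theta$. They do not replace \cite{fhn} on the locus $e=\pm c$, where
that paper obtains $G_2$ holonomy without any non-degeneracy assumption. We
take from \cite{fhn} the strategy of working in weighted spaces on $B$, and
the construction of the linear solutions in section \ref{sixlin} is
essentially theirs. Second-order obstructions to Einstein deformations go
back to Koiso \cite{koiso}. The almost-K\"ahler curvature identities that we
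use are taken from \cite{adm,ad}.

Section 2 reduces the lifting problem to finitely many equations, and
section 3 computes these for Calabi-Yau spaces. Section 4 treats 3-folds,
section 5 treats $G_2$ manifolds, and section 6 gives examples in higher
dimensions.

\section{Kaluza-Klein lifts of AC metrics}

\subsection{General discussion}\label{gen}

Let $(B,g_0)$ be complete and Ricci-flat, of dimension $n\ge6$. We assume
that it is AC: outside a compact set, $g_0$ differs from a cone metric
$dr^2+r^2g_\Sigma$, with $\Sigma$ compact and connected, by a tensor
decaying as a negative power of $r$. Here and below, each derivative is
understood to improve the decay by one power.

Let $M\to B$ be a principal circle bundle with connection $\theta$ and
curvature $F=d\theta$, and put $c=[F]$. Cohomology is real unless otherwise
stated, and juxtaposition denotes the cup product. We seek metrics
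\be
\hat g=e^{-2u/(n-2)}\,g+\vep^2\,e^{2u}\,\theta^2\,.\label{kk}
\ee
With $\lambda=2(n-1)/(n-2)$, the standard Kaluza-Klein reduction shows that
$\hat g$ is Ricci-flat if and only if
\begin{align}
&\Ric(g)={\cal T}\equiv\tfrac12\lambda\,du\otimes du+\tfrac12\vep^2
e^{\lambda u}\Big(F\circ F-\frac{|F|^2}{n-2}\,g\Big)\,,\label{ein}\\
&\Delta u=-\tfrac12\vep^2e^{\lambda u}|F|^2\,,\qquad
\delta(e^{\lambda u}F)=0\,.\label{mat}
\end{align}
Here $(F\circ F)_{ab}=F_{ac}F_b{}^c$, $\delta$ is minus the divergence, and
$\Delta=d\delta+\delta d$. Forms are normed so that
$|F|^2=\frac12F_{ab}F^{ab}$, and symmetric tensors by full contraction.

Let $\beta_g k=\delta k+\frac12d\,{\rm tr}\,k$ be the Bianchi operator, and
$\Delta_L$ the Lichnerowicz operator. We shall use the identities
\cite{besse}
\be
\Ric'_g(k)=\tfrac12\Delta_Lk-\delta^*\beta_gk\,,\qquad
\beta_g\Ric(g)=0\,,\qquad
\beta_g\delta^*W=\tfrac12(\nabla^*\nabla-\Ric)\,W\,.\label{bian}
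\ee
When (\ref{mat}) holds the stress tensor is conserved, which means that
$\beta_g{\cal T}=0$.

We write $C_\mu$ for the weighted H\"older space of tensors that are
$O(r^\mu)$, with a fixed large number of derivatives. This number drops in
the usual way under differential operators, and we suppress it. Three
standard facts about AC Ricci-flat spaces will be needed.
\begin{itemize}
\item[(A)] A decaying tensor annihilated by $\nabla^*\nabla$ is zero, by the
maximum principle. On functions and 1-forms $\Delta=\nabla^*\nabla$, and it
is an isomorphism $C_{-\mu}\to C_{-\mu-2}$ for $0<\mu<n-2$.
\item[(B)] For $\mu$ outside a discrete set determined by the cone, $\Delta$
and $\Delta_L$ are Fredholm from $C_\mu$ to $C_{\mu-2}$. The image is the
$L^2$ annihilator of the kernel in $C_{2-n-\mu}$, and this kernel is
unchanged under small changes of $\mu$ \cite{lm,marshall}.
\item[(C)] $L^2$ harmonic $p$-forms are closed and co-closed. For $p<n/2$,
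orthogonal projection identifies $H^p_c(B)$ with the space of these forms.
For $p=n/2$, that space injects into $H^p(B)$ \cite{hhm}.
\end{itemize}

A consequence of (A) will be used several times. Let $G$ be a closed 2-form
with $\delta G\in C_{-\mu-2}$, where $0<\mu<n-2$, and solve
\be
\Delta b=-\delta G\,,\qquad b\in C_{-\mu}\,.\label{hodge}
\ee
Then $\delta b$ is a decaying harmonic function, so it vanishes, and $G+db$
is closed and co-closed. This form depends smoothly on the metric. Every
class in $H^2(B)$ has a representative $G$ that is pulled back from $\Sigma$
at large $r$. Taking $\mu=1$, we obtain a closed and co-closed
representative in $C_{-2}$. We denote the one in the class $c$ by $F_0$, and
choose a connection $\theta_0$ with curvature $F_0$.

\subsection{Linearised data at the Gromov-Hausdorff limit}\label{data}

The sources in (\ref{ein}) and (\ref{mat}) are of order $\vep^2$. At linear
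order the metric perturbation $h$ therefore obeys $\Ric'_{g_0}(h)=0$, and it
is unrelated to $F_0$. We call $(g_0,h)$ a {\it datum} if $h$ is a smooth
solution lying in $C_{-\nu}$ for some $\nu>0$. Decreasing $\nu$, we arrange
that $\nu<1$ and that (B) applies for $\mu=-\nu$ and $\mu=1-\nu$.

We shall allow the datum to adjust as $\vep$ varies. A {\it family} consists
of data $(g_s,h_s)$, with $g_s$ Ricci-flat and $s$ near $0\in\R^d$, such
that $g_s-g_0$ and $h_s$ are smooth functions of $s$ with values in
$C_{-\nu}$. The case $d=0$ is allowed. Regarding $h_s$ as an endomorphism,
we put
\be
\bar g(\vep,s)=g_s(e^{\vep h_s}\,\cdot\,,\cdot\,)\,,\qquad
\Ric(\bar g)=\vep^2R_s+O(\vep^3)\,.\label{bar}
\ee
By Taylor's theorem, $\vep^{-2}\Ric(\bar g)$ is smooth in $(\vep,s)$ with
values in $C_{-2-\nu}$. We write $F_s$ for the $g_s$-harmonic form obtained
from $F_0$ by (\ref{hodge}).

We say that the datum $(g_0,h_0)$ {\it lifts} to $M$ if, for all small
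$\vep>0$, there is a smooth Ricci-flat metric (\ref{kk}) with
\be
g-\bar g(\vep,s(\vep))=O(\vep^2)\ \hbox{ and }\ u=O(\vep^2)
\ \hbox{ in }C_{-\nu}\,,\qquad F\to F_0\ \hbox{ in }C_{-2}\,,
\label{lift}
\ee
where $s(\vep)\to0$. Such a metric is complete and ALC. The length of the
circle is everywhere close to $2\pi\vep$, so the dilaton is regular, and the
Gromov-Hausdorff limit as $\vep\to0$ is $(B,g_0)$.

Let $\cO$ be the kernel of $\Delta_L$ in $C_{2-n+\nu}$, for the metric
$g_0$. We assume in this section that $\cO$ has a basis $a_{j,0}$ which
extends to tensors $a_{j,s}\in C_{2-n}$, continuous in $s$, that are
transverse, traceless and annihilated by $\Delta_L$ for the metric $g_s$.
This assumption is empty if $\cO=0$, and it will be verified in all our
applications. Using the metric $g_s$, define
\be
\Theta_j(s)=\int_B\la F_s\circ F_s-2R_s\,,\,a_{j,s}\ra\,.\label{theta}
\ee
For $k\in C_{-\nu}$, the tensors $\Delta_Lk$ and $\Ric'_{g_s}(k)$ have zero
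pairing with $a_{j,s}$, because the boundary terms in the integration by
parts are $O(r^{-\nu})$.

\subsection{The non-linear equations}\label{nonlin}

Suppose first that a lift exists, and write $g=\bar g+\vep^2k$, with $k$
bounded in $C_{-\nu}$. Dividing (\ref{ein}) by $\vep^2$ gives
\be
R_s+\Ric'_{g_s}(k)=T_s+o(1)\ \hbox{ in }C_{-2-\nu}\,,\qquad
T_s\equiv\tfrac12\Big(F_s\circ F_s-\frac{|F_s|^2}{n-2}\,g_s\Big)\,,
\ee
at $s=s(\vep)$. Pairing with $a_{j,s}$ and letting $\vep\to0$, we find that
$\Theta_j(0)=0$.

For the converse we begin by eliminating the matter fields. For $g-g_0$
small in $C_{-\nu}$, put $\theta=\theta_0+b$ and $F=F_0+db$, and consider
\be
\Delta_gu+\tfrac12\vep^2e^{\lambda u}|F|_g^2=0\,,\qquad
\delta_g(e^{\lambda u}F)+d\delta_gb=0\,.\label{mat2}
\ee
Since $\delta_{g_0}F_0=0$, the left-hand sides define a smooth map from
$(u,b)\in C_{-\nu}\times C_{-1-\nu}$ to $C_{-2-\nu}\times C_{-3-\nu}$, with
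$g$ and $\vep^2$ as parameters. It vanishes when $g=g_0$, $\vep=0$, $u=0$
and $b=0$. Its derivative there is
\be
(u,b)\longmapsto(\Delta u\,,\ \Delta b+\lambda\,\delta(uF_0))\,,
\ee
which is invertible by (A). The implicit function theorem gives $u$ and $b$
as smooth functions of $(g,\vep^2)$.

The divergence of the second equation in (\ref{mat2}) shows that
$\delta_gb$ is harmonic. It decays, so it is zero, and (\ref{mat}) holds. At
$\vep=0$ the maximum principle gives $u=0$ for every $g$, and hence
$u=O(\vep^2)$. Thus $\vep^{-2}{\cal T}$ is a smooth function of $(g,\vep)$
with values in $C_{-2-\nu}$, and it equals $T_s$ at $(g_s,0)$.

Now put $g=\bar g(\vep,s)+\vep^2k$ with $k\in C_{-\nu}$, and define
\be
\Phi(\vep,s,k)=\vep^{-2}\big(\Ric(g)-{\cal T}\big)
+\delta_g^*\,\beta_{\bar g}k\ \in C_{-2-\nu}\,.
\ee
This is smooth across $\vep=0$, because
\be
\vep^{-2}\Ric(g)=\vep^{-2}\Ric(\bar g)
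+\int_0^1\Ric'_{\bar g+t\vep^2k}(k)\,dt\,.
\ee
By (\ref{bian}),
\be
\Phi(0,s,k)=\tfrac12\Delta_L^{g_s}k+R_s-T_s\,,\qquad
\int_B\la\Phi(0,s,k),a_{j,s}\ra=-\tfrac12\Theta_j(s)\,.\label{pair}
\ee

Assume that all $\Theta_j(0)$ vanish. By (B) there is a tensor $k_0$ with
$\Phi(0,0,k_0)=0$. Take difference quotients at $s=0$ in the second equation
of (\ref{pair}), with $k=k_0$. Since $\Phi$ vanishes at $s=0$, only the
continuity of $a_{j,s}$ is needed, and we obtain
\be
\int_B\la\partial_s\Phi(0,0,k_0),a_{j,0}\ra
=-\tfrac12\,\partial_s\Theta_j(0)\,.
\ee
If the derivative of $\Theta=(\Theta_j)$ is surjective, the image of
$\partial_s\Phi$ therefore spans the cokernel of $\Delta_L$. The derivative
of $\Phi$ with respect to $(s,k)$ is then surjective, with
finite-dimensional kernel. The implicit function theorem gives a smooth
curve $(s(\vep),k(\vep))$ through $(0,k_0)$ along which $\Phi=0$.

It remains to remove the gauge term. Applying $\beta_g$ to $\Phi=0$ shows
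that $W=\beta_{\bar g}k\in C_{-1-\nu}$ satisfies
$(\nabla^*\nabla-\Ric)W=0$ for the metric $g$. As $\vep\to0$, this operator
converges in norm to the isomorphism in (A). So $W=0$ for small $\vep$, and
(\ref{ein}) holds. The gauge-fixed system is elliptic, and so the solution
is smooth. We have proved the following.

\begin{result}\label{rgen}
In the setting of section \ref{data}, if the datum $(g_0,h_0)$ lifts to $M$
then $\Theta(0)=0$. If $\Theta(0)=0$ and $d\Theta(0)$ is surjective, then it
lifts, with $s(\vep)=O(\vep)$. In particular, if $\cO=0$ then every datum
lifts to every circle bundle over $B$.
\end{result}

\subsection{Irreducibility of the lifted metrics}\label{irr}

Suppose that $c\ne0$. We first note that $g_0$ is locally irreducible. The
group $\pi_1(B)$ is finite \cite{anderson}, so the universal cover has
Euclidean volume growth and curvature tending to zero. If it were a product,
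both factors would be non-compact, and the curvature decay would force both
to be flat. Then $B=\R^n$, which is excluded by $c\ne0$. Since $g_0$ is real
analytic, it is irreducible on every ball $U\subset B$.

Over $U$ let $z$ be the fibre coordinate, and put $x=\vep z$. On
$U\times\R$ the metrics $\hat g$ converge in $C^1$ to $g_0+dx^2$. Parallel
tensors of fixed norm for $\hat g$ therefore converge, along subsequences,
to parallel tensors of the limit. The only proper parallel distributions of
the limit are $TU$ and $\R\,\partial_x$. Apply this to orthogonal
projectors. It follows that for small $\vep$ every proper parallel
distribution on the universal cover $\widetilde M$ has rank 1 or $n$, and
that no parallel line is horizontal over $U$.

If $\widetilde M$ were reducible, it would thus have a parallel line. This
line would be unique, since two would span a distribution of rank 2. Let $w$
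be a parallel unit 1-form along it, and let $\xi$ generate the circle
action. Uniqueness gives ${\cal L}_\xi w=0$, so $w(\xi)$ is constant, and it
is non-zero. The form $w/w(\xi)$ is then invariant under deck
transformations, and it defines a flat connection on $M$. This contradicts
$c\ne0$.

So $\hat g$ is locally irreducible for small $\vep$. It is not locally
symmetric, since it is Ricci-flat and not flat. When $n$ is even, Berger's
classification \cite{besse} shows that its restricted holonomy is $SO(n+1)$,
or possibly $G_2$ if $n=6$.

\section{Almost-K\"ahler perturbations of Calabi-Yau metrics}

Now let $n=2m\ge6$, and let $g_0$ be Calabi-Yau, with K\"ahler form
$\omega_0=g_0(J\cdot,\cdot)$, K\"ahler class $\kappa$ and parallel
holomorphic volume form $\Omega$. We assume that
\be
\hbox{$B$ has no non-zero $L^2$ harmonic form of type $(m-1,1)$.}
\label{hyp}
\ee
By (C) this holds if $H^m(B)=0$. It also holds if $B$ deformation retracts
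onto a compact Fano submanifold $Z$. Indeed $H^{m-1,1}(Z)=0$, trivially if
$\dim_\C Z<m-1$, and by Serre duality with $H^{m-2}(Z,{\cal O}_Z)=0$ if
$\dim_\C Z=m-1$. A closed $(m-1,1)$-form is then exact on $Z$, and hence on
$B$, and (C) applies.

\subsection{Harmonic forms and K\"ahler moduli}\label{moduli}

The Laplacian $\Delta$ preserves the type and Lefschetz decompositions. It
equals $\nabla^*\nabla$ on $(p,0)$-forms and on their products with
$\omega_0$. By (A), every decaying harmonic 2-form is therefore primitive
and of type $(1,1)$.

We can vary the K\"ahler class in a family. For small $s\in H^2(B)$ let
$G_s\in C_{-2}$ be the harmonic representative, and consider
\be
\omega_s=\omega_0+G_s+i\partial\bar\partial v\,,\qquad
\omega_s^m=\omega_0^m\,.
\ee
Since $G_s$ is primitive, $\omega_s^m/\omega_0^m-1$ lies in $C_{-3}$ for
$v\in C_{-1}$. Its derivative with respect to $v$ is a multiple of $\Delta$,
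and is invertible by (A). We obtain Calabi-Yau metrics $g_s$ in all nearby
classes, with $g_s-g_0\in C_{-2}$ smooth in $s$. In all the families below,
the metrics $g_s$ are chosen from among these.

Next we find $\cO$. There are parallel bundle maps which identify
$J$-invariant symmetric tensors with $(1,1)$-forms, and which embed the
anti-invariant ones in the $(m-1,1)$-forms by contraction with $\Omega$.
Like all parallel bundle maps, they intertwine $\Delta_L$ with $\Delta$.
Elements of $\cO$ are square integrable, since $\nu<1$ and $n\ge6$. By
(\ref{hyp}) they are $J$-invariant, and so they correspond to $L^2$ harmonic
2-forms.

Conversely, take $E\in H_{2m-2}(B)\cong H^2_c(B)$, and apply (\ref{hodge})
to a compactly supported form $G$ Poincar\'e dual to $E$. Any $\mu<n-2$ is
allowed, so we get a closed and co-closed form
\be
\alpha_E=G+db\,,\qquad b=O(r^{2-n+\eta})\,,\qquad
\alpha_E=O(r^{1-n+\eta})\,,\label{alpha}
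\ee
for every $\eta>0$. By (C), these are all the $L^2$ harmonic 2-forms. They
are primitive and of type $(1,1)$, so the tensors
$a_E=\alpha_E(\cdot,J\cdot)$ are transverse and traceless. They are defined
for each $g_s$, and they vary smoothly with $s$. Thus
$\cO\cong H_{2m-2}(B)$, the assumption of section \ref{data} holds, and
$\Theta$ takes values in $H^{2m-2}(B)$.

\subsection{The obstruction}\label{obs}

We call a datum $(g,h)$ {\it almost K\"ahler} if $g$ is one of the above
Calabi-Yau metrics and $h(J\cdot,J\cdot)=-h$. We drop the index $s$. The
endomorphism $e^{\vep h/2}$ preserves $\omega$. Hence $\bar g$ is an
almost-K\"ahler metric with the same symplectic form $\omega$, and it has
the complex volume form $\Omega_\vep=(e^{\vep h/2})^*\Omega$. Its
first-order torsion $N$, which is equivalent to the Nijenhuis tensor, is
defined by
\be
\nabla^{\bar g}_X\,\omega=\vep\,N_X+O(\vep^2)\,.
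\ee
Using an orthonormal frame $e_a$, we form two symmetric tensors from it:
\be
\cA(X,Y)=\sum_a\la X\hk N_{e_a},\,Y\hk N_{e_a}\ra\,,\qquad
\cB(X,Y)=\la N_X,N_Y\ra\,.\label{ab}
\ee

Consider first the Maxwell term in (\ref{theta}). At a point, diagonalise
the primitive $(1,1)$-form $F$, with eigenvalues $f_i$, and let $\alpha_i$
be the diagonal entries of $\alpha_E$. Since $\sum f_i=\sum\alpha_i=0$, the
sum of $f_if_j\alpha_k$ over distinct $i,j,k$ is $2\sum f_i^2\alpha_i$. This
says that
\be
\la F\circ F,a_E\ra\,{\rm vol}
=\frac1{(m-3)!}\,F\wedge F\wedge\alpha_E\wedge\omega^{m-3}\,,
\ee
since the off-diagonal entries of $\alpha_E$ contribute to neither side. By
Stokes' theorem the term $db$ in (\ref{alpha}) drops out of the integral,
leaving
\be
\int_B\la F\circ F,a_E\ra=\frac{c^2\kappa^{m-3}\cdot E}{(m-3)!}\,.
\label{max}
\ee

For the gravitational term we use two identities that hold on every
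almost-K\"ahler manifold \cite{adm,ad}:
\be
\rho^*-\rho=\tfrac12\nabla^*\nabla\omega\,,\qquad
\gamma=\rho^*-\tfrac12\phi\,.\label{ak}
\ee
Here $\rho$ is the 2-form associated with the $J$-invariant part of the
Ricci tensor, and $\rho^*$ is the curvature operator applied to $\omega$.
Also $\phi(X,Y)=\la\nabla_{JX}\omega,\nabla_Y\omega\ra$, and $\gamma$ is the
Ricci form of the canonical Hermitean connection. Applying $\nabla^*\nabla$
to $J^2=-1$ shows that the part of $\nabla^*\nabla J$ commuting with $J$ is
$-J\sum_a(\nabla_aJ)^2$. Let a superscript $+$ denote the $J$-invariant
part. For the metric $\bar g$, (\ref{ak}) then gives
\be
\gamma^+=\vep^2\,\big(R^++\tfrac12\cA-\tfrac12\cB\big)(J\cdot,\cdot)
+O(\vep^3)\,.\label{gam}
\ee

The form $\Omega_\vep$ trivialises the canonical bundle. Consequently
$\gamma=\vep\,dA_1+\vep^2dA_2+O(\vep^3)$, with globally defined 1-forms
$A_i\in C_{-1-\nu}$. By (\ref{gam}), $dA_1$ is of type $(2,0)+(0,2)$. Its
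Hodge dual is then $dA_1\wedge\omega^{m-2}/(m-2)!$, so it is harmonic. Since
it decays, it vanishes.

Thus $\gamma=O(\vep^2)$, and the $\vep^2$ coefficient in (\ref{gam}) is the
$(1,1)$ part of $dA_2$ for the unperturbed complex structure. This has zero
pairing with the co-closed $(1,1)$-form $\alpha_E$, the boundary term being
$O(r^{-\nu})$. Therefore
\be
-2\int_B\la R,a_E\ra=\int_B\la\cA-\cB,a_E\ra\,.
\ee
Combining this with (\ref{max}), Result \ref{rgen} and section \ref{irr}, we
arrive at our main result.

\begin{result}\label{rcy}
Let $B$ be an AC Calabi-Yau manifold of complex dimension $m\ge3$ satisfying
(\ref{hyp}), and let $M\to B$ be any circle bundle, of class $c$. For an
almost-K\"ahler datum, define $\Theta\in H^{2m-2}(B)$ by
\be
\Theta\cdot E=\frac{c^2\kappa^{m-3}\cdot E}{(m-3)!}
+\int_B\la\cA-\cB,a_E\ra\,,\qquad E\in H_{2m-2}(B)\,.\label{main}
\ee
If the datum lifts to complete Ricci-flat ALC metrics on $M$, then
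$\Theta=0$. Conversely, it lifts if $\Theta=0$ and it belongs to a family of
almost-K\"ahler data along which $d\Theta$ is surjective. If
$H^{2m-2}(B)=0$, every datum lifts. When $m\ge4$ and $c\ne0$, the lifted
metrics have holonomy $SO(2m+1)$ for small $\vep$.
\end{result}

\section{Lifts of Calabi-Yau 6-metrics}

\subsection{Linearised perturbations}\label{sixlin}

Let $m=3$, and write $\Omega=\psi^++i\psi^-$, normalised so that
$|\psi^\pm|^2=4$. Take any real class $e\in H^2(B)$ with $e\,\kappa=0$, and
let $G\in C_{-2}$ be its harmonic representative. We wish to solve
\be
\Delta\tau=G\label{tau}
\ee
for a 2-form $\tau\in C_{1-\nu}$. By (B), (C) and (\ref{alpha}), the
cokernel is spanned by the $\alpha_E$. Since ${*G}=-G\wedge\omega$, we have
\be
\int_B\la G,\alpha_E\ra=-e\,\kappa\cdot E=0\,,\label{solv}
\ee
and so a solution exists. We choose any one.

The 1-form $\delta\tau$ is harmonic and decays, so it vanishes. Hence
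$\chi=d\tau\in C_{-\nu}$ satisfies
\be
d\chi=0\,,\qquad\delta\chi=G\,,\qquad\Delta\chi=0\,.
\ee
By (A), its components of type $(3,0)+(0,3)$ and in $\omega\wedge\Lambda^1$
vanish. So $\chi$ is the real part of a primitive $(2,1)$-form.

There is then a unique anti-invariant symmetric tensor $h_e$ for which
${\rm Re}\,\Omega_\vep=\psi^++\vep\chi+O(\vep^2)$. It is obtained from
$\chi$ by a parallel bundle map, so $\Delta_Lh_e=0$. It is traceless, and
$\delta h_e$ vanishes because it is a decaying harmonic 1-form. By
(\ref{bian}), $(g,h_e)$ is an almost-K\"ahler datum. The Hodge star acts on
primitive $(2,1)$-forms as $\pm i$, so the variation of
${\rm Im}\,\Omega_\vep$ is $\pm{*\chi}$. Thus
\be
d\omega=0\,,\qquad d\,{\rm Re}\,\Omega_\vep=O(\vep^2)\,,\qquad
d\,{\rm Im}\,\Omega_\vep=\pm\vep\,G\wedge\omega+O(\vep^2)\,.\label{tors}
\ee
These are the conditions for almost special holonomy in \cite{cglp}, except
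that $G$ need not be the Kaluza-Klein field strength.

\subsection{Conditions for an exact lift}

The intrinsic torsion of any $SU(3)$ structure consists of an endomorphism
${\cal S}$ and a 1-form $\eta$ \cite{cs}, in terms of which
\begin{gather}
\nabla_X\omega={\cal S}X\hk\psi^+\,,\nonumber\\
\nabla_X\psi^+=-{\cal S}X\wedge\omega+\eta(X)\,\psi^-\,,\qquad
\nabla_X\psi^-=-J{\cal S}X\wedge\omega-\eta(X)\,\psi^+\,.
\end{gather}
Apply this to $(\omega,\Omega_\vep)$, with ${\cal S}=\vep S+O(\vep^2)$, and
antisymmetrise. The first equation of (\ref{tors}) says that $S$ annihilates
$\psi^+$, so that $S\in\mathfrak{sl}(3,\C)$. The second, separated into
types, says that $\eta=O(\vep^2)$ and that $S$ is symmetric. The third then
determines $S$, and we have
\be
N_X=SX\hk\psi^+\,,\qquad G=\pm2\,g(JS\cdot,\cdot)\,.\label{sg}
\ee

The form $\psi^+$ satisfies $|X\hk\psi^+|^2=2|X|^2$ and
\be
|Y\hk X\hk\psi^+|^2=|X|^2|Y|^2-\la X,Y\ra^2-\la X,JY\ra^2\,.
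\ee
From (\ref{ab}) we find $\cB=2\,g(S\cdot,S\cdot)$ and
$\cA=({\rm tr}\,S^2)\,g-2\,g(S\cdot,S\cdot)$, whence
\be
\cA-\cB=({\rm tr}\,S^2)\,g-G\circ G\,.
\ee
Up to a trace, the torsion therefore acts as a Maxwell field with the
opposite sign of stress tensor. Since $a_E$ is traceless, (\ref{max})
applied to $G$ reduces (\ref{main}) to
\be
\Theta=c^2-e^2\ \in H^4(B)\,.\label{ce}
\ee
This vanishes for $e=\pm c$, as it must in view of the $G_2$ metrics of
\cite{fhn}.

To obtain transversality we vary both $\kappa$ and $e$. Suppose that
multiplication by $e$ maps $H^2(B)$ onto $H^4(B)$. The map
$(\kappa,e)\mapsto(e\kappa,e^2)$ has derivative
\be
(\dot\kappa,\dot e)\longmapsto(e\dot\kappa+\dot e\kappa\,,\ 2e\dot e)\,.
\label{sub}
\ee
This is surjective, as one sees by choosing first $\dot e$ and then
$\dot\kappa$. The set $P=\{(\kappa,e):e\kappa=0\}$ is therefore smooth near
our point, and (\ref{ce}) is a submersion on it.

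We must check that $h_e$ extends to a family over $P$. Choose compactly
supported 2-forms $\zeta_j$ whose matrix of pairings with a basis of the
$\alpha_E$ is invertible. The operator
$(\tau,t)\mapsto\Delta\tau+\sum t_j\zeta_j$ is surjective, with
finite-dimensional kernel. Hence our solution of (\ref{tau}) extends to a
solution of $\Delta\tau+\sum t_j\zeta_j=G$ that is smooth in $(\kappa,e)$.
On $P$, pairing with the $\alpha_E$ and using (\ref{solv}) gives $t_j=0$.
This provides the required family, and Result \ref{rcy} applies.

\subsection{Holonomy}

Let $c\ne0$, and suppose that a lift of $(g_0,h_e)$ has restricted holonomy
$G_2$ along a sequence $\vep\to0$. We shall show that $e=\pm c$. The group
$\pi_1(M)$ is finite, because $\pi_1(B)$ is finite and $c\ne0$. Passing to
finite covers, we may take $B$ and $M$ to be simply connected.

The parallel associative 3-form $\varphi$ is unique up to sign, so it is
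circle invariant. Let $v=\xi/|\xi|$, and write
$\varphi=v\wedge\hat\omega+\hat\psi$. Then $(\hat\omega,\hat\psi)$ is an
$SU(3)$ structure on $B$ for the quotient metric
$\check g=e^{-u/2}g=\bar g+O(\vep^2)$. For horizontal $X$ we have
$\hat\nabla_Xv=\frac12\vep\,e^u\,X\hk F$. Differentiating
$\hat\omega=v\hk\varphi$ gives
\be
\check\nabla_X\hat\omega=\tfrac12\vep\,e^u\,(X\hk F)\hk\hat\psi\,.
\label{g2}
\ee
As in section \ref{irr}, a subsequence of $(\hat\omega,\hat\psi)$ converges
locally uniformly to a parallel $SU(3)$ structure for $g_0$. The holonomy of
$g_0$ is $SU(3)$. Changing the sign of $\varphi$ if necessary, the limit is
therefore $\omega_0$ together with a constant phase rotation of $\psi^+$.

Put $\sigma=(\hat\omega-\omega_{s(\vep)})/\vep$. By (\ref{sg}) and
(\ref{g2}), there is a constant angle $\vartheta$ such that
\be
\check\nabla_X\sigma\longrightarrow(LX-SX)\hk\psi^+\,,\qquad
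LX\equiv\tfrac12(\cos\vartheta+J\sin\vartheta)(X\hk F_0)\,,
\ee
locally uniformly. With respect to $\check g$, both $\hat\omega$ and
$\omega_{s(\vep)}$ define endomorphisms with square $-1+O(\vep^2)$.
Subtracting these two relations shows that any limit of $\sigma$, or of
$\sigma$ divided by constants tending to infinity, is anti-invariant.

If $\sigma$ were unbounded at a point, normalising it would give in the
limit a non-zero parallel anti-invariant 2-form. There is none for holonomy
$SU(3)$. So a subsequence of $\sigma$ converges to $V\hk\psi^+$, where $V$
is a vector field with
\be
\nabla V=L-S=O(r^{-2})\,.
\ee
In particular $V$ is bounded. Also $\nabla^*\nabla V=0$, since $F_0$ and $G$
are co-closed.

If $V$ did not tend to zero at infinity, rescaling large annuli would
produce a non-zero parallel vector field on an annulus of the cone. Its
radial component $f$ would be a non-zero solution of
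$\nabla^2f=-f g_\Sigma$ on $\Sigma$. By Obata's theorem $\Sigma$ would be
the unit sphere, and volume comparison would make $B$ flat. Hence $V$
decays, and by (A) it vanishes.

Thus $L=S$. As an endomorphism $F_0$ is antisymmetric and non-zero, while
$JF_0$ and $S$ are symmetric. So $\cos\vartheta=0$, and (\ref{sg}) gives
$G=\pm F_0$. Together with section \ref{irr}, this completes the proof of
the following.

\begin{result}\label{rsix}
Let $B$ be an AC Calabi-Yau 3-fold satisfying (\ref{hyp}), let $M\to B$ be a
circle bundle of class $c$, and let $e\in H^2(B)$ satisfy $e\,\kappa=0$. If
$(g_0,h_e)$ lifts to $M$, then $e^2=c^2$. Conversely, it lifts if $e^2=c^2$
and $e\cup H^2(B)=H^4(B)$. If in addition $c\ne0$ and $e\ne\pm c$, the
lifted metrics have holonomy $SO(7)$ for small $\vep$.
\end{result}

\subsection{Explicit discussion}

Suppose first that $c\ne0$, $c\,\kappa=0$ and $c\cup H^2(B)=H^4(B)$. By
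(\ref{sub}), the pairs $(\kappa',e)$ near $(\kappa,c)$ to which Result
\ref{rsix} applies form a manifold of dimension $2(b_2-b_4)$. The $G_2$ data
$e=c$ form a submanifold of dimension $b_2-b_4$. This number is positive, as
we now check. Multiplication by $c$ annihilates $\kappa$, which settles the
case $\kappa\ne0$. If $\kappa=0$, then
$\int|\alpha_E|^2=-\int\alpha_E\wedge\alpha_E\wedge\omega_0=0$ for all $E$
by (\ref{alpha}), so $b_4=0<b_2$. Every such $G_2$ datum is therefore a
limit of data whose lifts have holonomy $SO(7)$.

A small resolution of a 3-fold cone retracts onto a union of curves, so
$H^3(B)=H^4(B)=0$. Then $c$ and $e$ are unrestricted. On the resolved
conifold, every real multiple of the perturbation found in \cite{cglp} lifts
exactly, with the Kaluza-Klein field held fixed. Result \ref{rsix} applies
equally to the infinite sequence of small resolutions used in \cite{fhn}.
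Each of the infinitely many simply connected 7-manifolds obtained there thus
also has complete Ricci-flat ALC metrics of holonomy $SO(7)$.

For examples with a compact divisor, let $Z$ be an Einstein-K\"ahler del
Pezzo surface with $b_2\ge2$. Its canonical bundle $B=K_Z$ has an AC
Calabi-Yau metric in every K\"ahler class \cite{goto,ch}. Here $H^3(B)=0$,
and the cup product is the intersection form of $Z$, of signature
$(1,b_2-1)$. This form is negative definite on $\kappa^\perp$, and every
$e\ne0$ satisfies $e\cup H^2=H^4$.

If $c^2>0$, none of the data $h_e$ lifts. If $c^2<0$, then {\it for every
K\"ahler class} there is a sphere $S^{b_2-2}$ of classes $e$ whose data
lift. For $Z=\CP^1\times\CP^1$ and $c=2\pi(p,-q)$ with $pq>0$, the ratio of
the areas of the two 2-spheres is thus arbitrary, whereas $G_2$ holonomy
fixes it. If $c/2\pi$ is the class of an exceptional curve, then $c^2<0$ but
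$c\,\kappa\ne0$ for all K\"ahler classes. In that case the construction of
\cite{fhn} is obstructed throughout the K\"ahler cone, while Ricci-flat
lifts exist throughout it.

\section{Lifts of almost $G_2$ metrics}

Now let $(B,g_0)$ be a 7-dimensional AC manifold of $G_2$ holonomy, and
suppose that the natural map $H^3_c(B)\to H^3(B)$ is zero. Contraction with
the associative 3-form embeds symmetric tensors in 3-forms, and intertwines
$\Delta_L$ with $\Delta$. An element of $\cO$ therefore gives a harmonic
3-form $\chi=O(r^{-5+\nu})$. This is square integrable, and so it is closed
and co-closed.

Integrating radially inwards from infinity, we can write $\chi=d\tau_0$ at
large $r$, with $\tau_0=O(r^{-4+\nu})$. Extend $\tau_0$ smoothly over $B$.
Then $\chi-d\tau_0$ is closed and compactly supported, so by assumption it
equals $d\tau_1$. The form $\tau_1$ is closed at large $r$. After adding an
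exact form, it is pulled back from $\Sigma$ there, and so it is $O(r^{-2})$.
Hence $\chi=d\tau$ with $\tau=O(r^{-2})$, and
\be
\int_{r\le r_0}|\chi|^2=\int_{r=r_0}\tau\wedge{*\chi}=O(r_0^{\,\nu-1})\,.
\ee
Since $\nu<1$, we conclude that $\chi=0$. Thus $\cO=0$, and Result
\ref{rgen} gives the following.

\begin{result}\label{rseven}
Let $B$ be an AC manifold of $G_2$ holonomy for which $H^3_c(B)\to H^3(B)$
is zero. Then every datum on $B$, including $h=0$, lifts to complete
Ricci-flat ALC metrics on every circle bundle over $B$.
\end{result}

The manifolds of \cite{bs,gpp} retract onto $S^3$, $S^4$ or $\CP^2$, and the
AC manifolds of \cite{fhn2} retract onto $S^2\times S^3$. In each case
either $H^3$ or $H^3_c\cong H_4$ vanishes, so Result \ref{rseven} applies.
On the $\R^3$ bundle over $\CP^2$, the almost $G_2$ perturbation of
\cite{cglp} decays as $r^{-1}$ relative to the metric. It therefore lifts
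exactly for any amplitude, and not only for the value required by Spin(7)
holonomy.

\section{Ricci-flat lifts in higher dimensions}

For $m\ge4$, take $h=0$ in Result \ref{rcy}, and let the K\"ahler class vary
as in section \ref{moduli}. Then $\Theta=c^2\kappa^{m-3}/(m-3)!$, with
derivative $\dot\kappa\mapsto c^2\kappa^{m-4}\dot\kappa/(m-4)!$. This gives
a purely cohomological criterion.

\begin{result}\label{rhigh}
Let $B$ be AC Calabi-Yau of complex dimension $m\ge4$, satisfying
(\ref{hyp}), and let $M\to B$ have class $c\ne0$. If $(g_0,0)$ lifts to $M$,
then $c^2\kappa^{m-3}=0$. If this holds and
$c^2\kappa^{m-4}\cup H^2(B)=H^{2m-2}(B)$, then $M$ has complete Ricci-flat
ALC metrics of holonomy $SO(2m+1)$ that collapse to $(B,g_0)$.
\end{result}

Both conditions are empty when $B$ is a holomorphic vector bundle of rank at
least two over a Fano manifold, and (\ref{hyp}) then holds. Examples are
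Calabi's hyper-K\"ahler metrics on $T^*\CP^k$ for $k\ge2$, and the small
resolutions associated with flag manifolds in \cite{ch}.

For examples with a non-trivial obstruction, let $Z=Z_1\times Z_2$ be a
product of Fano Einstein-K\"ahler manifolds, of complex dimensions
$k,l\ge1$ with $k+l=m-1\ge3$. The factors need not have any continuous
symmetry. Take $B=K_Z$, which satisfies (\ref{hyp}) and has AC Calabi-Yau
metrics in all K\"ahler classes \cite{goto,ch}. Let $x$ and $y$ be the
primitive positive integral classes proportional to $c_1(Z_1)$ and
$c_1(Z_2)$. For positive integers $p$ and $q$, put
\be
c=2\pi\,(p\,x-q\,y)\,,\qquad\kappa=t_1\,x+t_2\,y\,,\qquad
t=\frac{p\,t_2}{q\,t_1}\,.
\ee

The number $\kappa^{m-1}\cdot Z$ is a positive multiple of $t_1^k\,t_2^l$.
Differentiating twice in the direction $c$ shows that
$c^2\kappa^{m-3}\cdot Z$ is a positive function times
\be
k(k-1)\,t^2-2kl\,t+l(l-1)\,.
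\ee
For $k=1$ this has the simple positive root $t=(l-1)/2$. For $k\ge2$ its
discriminant is $4kl(k+l-1)>0$, and its larger root is positive. Since
$H^{2m-2}(B)=\R$, both conditions of Result \ref{rhigh} hold at a simple
root. Every such pair $(p,q)$ therefore gives complete Ricci-flat ALC
metrics of holonomy $SO(2m+1)$.

In particular, take $Z=\CP^1\times\CP^{m-2}$ with $p$ and $q$ coprime. Then
$M$ is simply connected. By the Gysin sequence, $H^4(M;{\mathbb Z})$ is the
quotient of the lattice spanned by $xy$ and $y^2$ by the elements $q\,xy$
and $p\,xy-q\,y^2$, and so it has order $q^2$. The construction thus yields
infinitely many homotopy types in every odd dimension $2m+1\ge9$, in
addition to those obtained in dimension seven.

\begin{thebibliography}{99}

\bibitem{cglp} M. Cveti\v c, G.W. Gibbons, H. L\"u and C.N. Pope,
{\it Almost special holonomy in type IIA\&M theory}, hep-th/0203060.

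\bibitem{fhn} L. Foscolo, M. Haskins and J. Nordstr\"om, {\it Complete
non-compact $G_2$-manifolds from asymptotically conical Calabi-Yau 3-folds},
arXiv:1709.04904.

\bibitem{fhn2} L. Foscolo, M. Haskins and J. Nordstr\"om, {\it Infinitely
many new families of complete cohomogeneity one $G_2$-manifolds: $G_2$
analogues of the Taub-NUT and Eguchi-Hanson spaces}, arXiv:1805.02612.

\bibitem{fhn3} L. Foscolo, M. Haskins and J. Nordstr\"om, {\it Complete
noncompact $G_2$-manifolds with ALC asymptotics}, arXiv:2604.14704.

\bibitem{fos} L. Foscolo, {\it Complete noncompact Spin(7) manifolds from
self-dual Einstein 4-orbifolds}, Geom. Topol. {\bf 25} (2021).

\bibitem{cav} N. Cavalleri, {\it Complete non-compact Spin(7)-manifolds from
$T^2$-bundles over asymptotically conical Calabi-Yau manifolds}, preprint
(2024).

\bibitem{besse} A.L. Besse, {\it Einstein manifolds}, Springer (1987).

\bibitem{bohm} C. B\"ohm, {\it Non-compact cohomogeneity one Einstein
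manifolds}, Bull. Soc. Math. France {\bf 127} (1999).

\bibitem{chen} D. Chen, {\it Examples of Einstein manifolds in odd
dimensions}, arXiv:1103.0817.

\bibitem{koiso} N. Koiso, {\it Rigidity and infinitesimal deformability of
Einstein metrics}, Osaka J. Math. {\bf 19} (1982).

\bibitem{adm} V. Apostolov, T. Dr\u aghici and A. Moroianu, {\it A splitting
theorem for K\"ahler manifolds whose Ricci tensors have constant
eigenvalues}, Int. J. Math. {\bf 12} (2001) 769, math/0007122.

\bibitem{ad} V. Apostolov and T. Dr\u aghici, {\it The curvature and the
integrability of almost-K\"ahler manifolds: a survey}, math/0302152.

\bibitem{lm} R.B. Lockhart and R.C. McOwen, {\it Elliptic differential
operators on noncompact manifolds}, Ann. Scuola Norm. Sup. Pisa {\bf 12}
(1985).

\bibitem{marshall} S.P. Marshall, {\it Deformations of special Lagrangian
submanifolds}, D.Phil. thesis, Oxford (2002). See also Appendix B of
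\cite{fhn}.

\bibitem{hhm} T. Hausel, E. Hunsicker and R. Mazzeo, {\it Hodge cohomology
of gravitational instantons}, Duke Math. J. {\bf 122} (2004).

\bibitem{anderson} M.T. Anderson, {\it On the topology of complete manifolds
of non-negative Ricci curvature}, Topology {\bf 29} (1990).

\bibitem{cs} S. Chiossi and S. Salamon, {\it The intrinsic torsion of
$SU(3)$ and $G_2$ structures}, in Differential Geometry, Valencia 2001,
World Scientific (2002).

\bibitem{goto} R. Goto, {\it Calabi-Yau structures and Einstein-Sasakian
structures on crepant resolutions of isolated singularities}, J. Math. Soc.
Japan {\bf 64} (2012).

\bibitem{ch} R.J. Conlon and H.-J. Hein, {\it Asymptotically conical
Calabi-Yau manifolds, I}, arXiv:1205.6347.

\bibitem{bs} R.L. Bryant and S. Salamon, {\it On the construction of some
complete metrics with exceptional holonomy}, Duke Math. J. {\bf 58} (1989).

\bibitem{gpp} G.W. Gibbons, D.N. Page and C.N. Pope, {\it Einstein metrics
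on $S^3$, $\R^3$ and $\R^4$ bundles}, Commun. Math. Phys. {\bf 127} (1990).

\end{thebibliography}

\end{document}
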